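\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{note*}{Note}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dvol}{\,d\mathrm{vol}}

\title{Volume and fundamental group of Einstein $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that a closed $4$-manifold with $\Ric=-3g$ whose fundamental group is not virtually polycyclic satisfies
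$$\Vol(M,g)\geqslant v(\chi(M))>0.$$
This requires no bound on the diameter or the sectional curvature, and it applies when the simplicial volume and the Seiberg-Witten invariants vanish. It comes from a result valid for every fundamental group: Einstein $4$-manifolds with $\Ric=-3g$, bounded energy and volume tending to zero have limits of dimension at most one. We deduce a gap for Einstein constants, and compactness and finiteness theorems with no volume hypothesis. The proof bounds the size of the collapsing orbits near the points where curvature concentrates, without using any information on the bubbles.
\end{abstract}

\maketitle

\section*{Introduction}
\renewcommand{\thetheorem}{\Alph{theorem}}

Let $(M,g)$ be a complete Einstein four-manifold with $\Ric=-3g$. We write $R$ for its curvature operator and $\E(U):=(8\pi^2)^{-1}\int_U|R|^2\dvol$ for the \emph{energy} of $U\subset M$. The trace of $R$ is $-6$, so $|R|^2\geqslant6$. If $M$ is closed, the Chern-Gauss-Bonnet formula therefore bounds the volume from above:
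\begin{equation}\label{eq:upper}
 \frac3{4\pi^2}\Vol(M)\leqslant\E(M)=\chi(M).
\end{equation}
A lower bound is the missing ingredient in the compactness theory of Einstein metrics \cite{And92,CT06,And10}. Without it, a sequence of metrics on $M$ may collapse everywhere while its curvature concentrates at finitely many points. Much is now known about the complete Ricci-flat manifolds which model this concentration. Ozuch \cite{Ozu26} showed that their energy is equal to $b_2$ up to a universal constant, and Li and Zhang \cite{LZ26} classified their asymptotic cones when the energy is finite.

Here we turn to the collapsing Einstein manifolds themselves, and show that a large fundamental group prevents the collapse.

\begin{theorem}\label{thm:main}
For every $N>0$ there is $v(N)>0$ with the following property. Let $(M,g)$ be a complete connected $4$-manifold with $\Ric=-3g$ and $\E(M)\leqslant N$. If $\pi_1(M)$ is not virtually polycyclic, then
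$$\Vol(M)\geqslant v(N).$$
\end{theorem}

The hypothesis holds for instance if $\pi_1(M)$ contains a nonabelian free group.

\begin{remark*}
The classical lower bounds on the volume come from the simplicial volume or the volume entropy \cite{Gro82}, or from Seiberg-Witten theory \cite{LeB99}. They hold for all metrics with $\Ric\geqslant-3g$, and Theorem \ref{thm:main} does not. For example, if $\Sigma$ is a surface of genus at least $2$, then $(\Sigma\times S^2)\#k(S^2\times S^2)$ satisfies the strict Hitchin-Thorpe inequality for large $k$, and collapses with sectional curvature bounded below by \cite{PP03}. Minimal elliptic surfaces over $\Sigma$ even collapse with bounded Ricci curvature \cite{LeB99}.
\end{remark*}

Theorem \ref{thm:main} is a consequence of the following description of all collapsed limits.

\begin{theorem}\label{thm:collapse}
Let $(M_j,g_j)$ be complete connected $4$-manifolds with
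\begin{equation}\label{eq:sequence}
 \Ric_{g_j}=-3g_j,\qquad \E(M_j)\leqslant N\qquad\text{and}\qquad\Vol(M_j)\to0 .
\end{equation}
For any base points, every subsequential pointed Gromov-Hausdorff limit of $(M_j,g_j)$ is a point, a segment, a circle, a half-line or a line.
\end{theorem}

\begin{remark*}
Under bounds on both the curvature and the diameter, collapse with negative or almost zero Ricci curvature was studied by Rong \cite{Ron98} and by Naber and Tian \cite{NT18}. The closest earlier work allowing curvature concentration is that of Lott \cite{Lot20}. His Proposition 2.10 excludes a negative Einstein constant on a limit of dimension $2$ or $3$, provided that the regular part of the limit is parabolic and that the volume of the collapsing orbits is bounded. We use his equations, and make neither assumption. The collapsed limits of hyperk\"ahler $4$-manifolds were determined by Sun and Zhang \cite{SZ24}. A sequel to \cite{LZ26} with applications to Einstein manifolds is announced there; we have not seen it.
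\end{remark*}

A closed Einstein manifold with $\Ric\geqslant0$ has a virtually abelian fundamental group. Hence the next two statements need no assumption on the sign of the Einstein constant.

\begin{corollary}\label{cor:moduli}
Let $M$ be a closed connected $4$-manifold whose fundamental group is not virtually polycyclic.
\begin{enumerate}
\item Every metric of unit volume on $M$ with $\Ric=\lambda g$ satisfies
$$-2\pi\sqrt{3\chi(M)}\leqslant\lambda\leqslant-3\sqrt{v(\chi(M))}<0.$$
\item Every sequence of Einstein metrics on $M$, scaled so that $\Ric=-3g$, has a subsequence which converges for suitable base points to a complete four-dimensional Einstein orbifold of finite volume.
\end{enumerate}
\end{corollary}

For these fundamental groups, the volume can also be removed from the finiteness theorem of Anderson and Cheeger \cite{AC91}.

\begin{corollary}\label{cor:finiteness}
Given $N$ and $D$, there are finitely many diffeomorphism types of closed connected Einstein $4$-manifolds such that $\chi(M)\leqslant N$, $|\lambda|\diam(M)^2\leqslant D$ and $\pi_1(M)$ is not virtually polycyclic.
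\end{corollary}

\subsection*{Strategy of proof}

By the $\varepsilon$-regularity theorem of Cheeger and Tian \cite{CT06}, a limit $X$ of \eqref{eq:sequence} has a finite singular set $S$. Away from $S$, it is locally the quotient of an Einstein $4$-manifold by Killing fields. If $X$ has dimension $2$ or $3$, the volume $\rho$ of their orbits is strictly subharmonic. This is no contradiction by itself, since $\rho$ could have poles on $S$.

We rule out poles by following geodesics from a point near $S$ to a fixed regular ball. Almost all of them miss $S$. The Riccati inequality shows that if $\rho$ were very large at the starting point, these geodesics would focus too much to cover the ball. It follows that every limit of dimension $2$ or $3$ has infinite measure.

It remains to find a limit of finite measure, which is delicate when the diameters are unbounded. We show that the cross sections of a long one-dimensional neck are strictly convex, so that a neck remains a neck in the direction in which its volume decreases. This propagation of smallness is similar in spirit to the stopping argument of \cite[Section 2]{LZ26}. We then cut $M_j$ along necks. If a piece is not one-dimensional, its boundary has negligible volume, and the chopping method of \cite{CG91,CT06,Ozu26} concentrates its volume near one singular point.

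\begin{note*}
The constant $v(N)$ is obtained by contradiction and is not explicit. We do not determine which of the limits in Theorem \ref{thm:collapse} occur, or whether the hypothesis on $\pi_1$ can be weakened. In Sections \ref{sec:limits} to \ref{sec:cut}, we fix a sequence of \emph{oriented} manifolds satisfying \eqref{eq:sequence}, and pass to subsequences freely. Constants $c$ and $C$ are positive and independent of $j$, and $N_r(K)$ is the open $r$-neighborhood of $K$.
\end{note*}

\subsection*{Use of AI tools}

This article was written by a language model.

\renewcommand{\thetheorem}{\thesection.\arabic{theorem}}
\section{Collapse away from finitely many points}\label{sec:limits}

By \cite[Theorem 0.8]{CT06}, there are $\varepsilon_0,c_0>0$ such that, for $r\leqslant1$, the bound $\int_{B_r(x)}|R|^2\dvol\leqslant\varepsilon_0$ implies $|R|\leqslant c_0r^{-2}$ on $B_{r/2}(x)$. The first two lemmas are variants of arguments of \cite{CT06}.

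\begin{lemma}\label{lem:singular}
There are nonempty sets $S_j\subset M_j$ of bounded cardinality such that
\begin{equation}\label{eq:curvature}
 |R|\leqslant C\bigl(1+d(\cdot,S_j)^{-2}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $r(x)$ be the largest $r\leqslant1$ with $\int_{B_r(x)}|R|^2\dvol\leqslant\varepsilon_0$, and put $B(x):=B_{r(x)}(x)$. The energy is finite, so $\{r<1\}$ is bounded and $\inf r>0$. We choose points $x_1,x_2,\dots$ successively. Among the points with $r<1$ whose ball is disjoint from the previous balls, we take one at which $r$ is at most twice its infimum over these points. The integral of $|R|^2$ on each $B(x_i)$ is $\varepsilon_0$, so there are at most $8\pi^2N/\varepsilon_0$ steps.

If $r(x)<1$, let $B(x_i)$ be the first chosen ball which meets $B(x)$. Then $r(x_i)\leqslant2r(x)$, so $d(x,x_i)\leqslant3r(x)$. Thus \eqref{eq:curvature} holds for the set $S_j$ made of the $x_i$ and of one arbitrary point.
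\end{proof}

\begin{lemma}\label{lem:chopping}
For large $j$, every closed set $K\subset M_j$ with $d(K,S_j)\geqslant2$ satisfies
$$\Vol K\leqslant C\Vol\bigl(N_1(K)\setminus K\bigr).$$
\end{lemma}

\begin{proof}
Assume first that $K$ is compact. The curvature is bounded on $N_1(K)$. The chopping theorem of \cite{CG91}, whose construction is local \cite[Section 3]{CT06}, gives a compact region $Z$ with smooth boundary such that
$$K\subset Z\subset N_1(K),\qquad|\II_{\partial Z}|\leqslant C\qquad\text{and}\qquad\Vol\partial Z\leqslant C\Vol\bigl(N_1(K)\setminus K\bigr).$$
By the Chern-Gauss-Bonnet formula, $|\E(Z)-\chi(Z)|\leqslant C\Vol\partial Z$. Both $\E(Z)$ and $\Vol\partial Z$ are at most $C\Vol M_j$, so the integer $\chi(Z)$ vanishes for large $j$. Since $|R|^2\geqslant6$, we get $\Vol K\leqslant C\E(Z)\leqslant C\Vol\partial Z$.

For noncompact $K$, apply this to $K\cap\overline{B_r(p)}$ and let $r\to+\infty$, using that $M_j$ has finite volume.
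\end{proof}

A \emph{limit} $(X,\mu)$ is a pointed measured Gromov-Hausdorff limit of a subsequence of $(M_j,p_j)$, for the measures $\Vol/\Vol B_1(p_j)$. We always assume that $S_j$ converges to a finite, possibly empty, set $S\subset X$. We use two facts which hold for any limit of manifolds with a lower bound on the Ricci curvature.
\begin{itemize}
\item[(a)] Minimizing geodesics of $X$ do not branch \cite{Den25}.
\item[(b)] If an open subset of $X$ is an interval, then $X$ is a segment, a circle, a half-line or a line. The density of $\mu$ is then continuous and positive away from the endpoints of $X$ \cite{KL16}.
\end{itemize}
By \eqref{eq:curvature}, the theory of collapse with bounded curvature applies on $X\setminus S$. We recall its conclusions from \cite{Fuk87,Fuk88,CFG92}; see \cite[Section 3]{Lot20} for an account in dimension $4$.
\begin{itemize}
\item[(c)] Let $x_j\to x\in X\setminus S$. On a ball of radius $c\min\{1,d(x,S)\}$, the metrics $\exp_{x_j}^*g_j$ converge smoothly to an Einstein metric, which we call the \emph{local model} at $x$. The ball around $x$ is its quotient by a closed pseudogroup of isometries, whose algebra $\mathfrak n$ of Killing fields is nilpotent of dimension $k\geqslant1$.
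\item[(d)] The points of principal orbit type form an open dense set $X_0\subset X\setminus S$ of full measure. It is a Riemannian manifold $(X_0,h)$ of dimension $d=4-k$. A minimizing geodesic which avoids $S$ and has its endpoints in $X_0$ lies in $X_0$.
\item[(e)] We have $\mu=\rho\dvol_h$, where $\rho=|K_1\wedge\dots\wedge K_k|$ in each local model for a suitable basis of $\mathfrak n$. In particular, $\rho$ is locally Lipschitz on $X\setminus S$. The set $\{\rho>0\}$ is a Riemannian orbifold which contains $X_0$ and on which $\rho$ is smooth.
\end{itemize}

We say that a limit is \emph{narrow} if it is a point or is as in (b), and \emph{wide} otherwise. On a wide limit we have $k\in\{1,2\}$, so $\mathfrak n$ is abelian. The Einstein equation of the local models then gives, on $\{\rho>0\}$,
\begin{equation}\label{eq:reduced}
 \Ric_h-\Hess\log\rho\geqslant-3h\qquad\text{and}\qquad\Delta_h\rho\geqslant3k\rho ,
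\end{equation}
by the last line of \cite[(2.3)]{Lot20} and by \cite[(2.9)]{Lot20}.

\begin{lemma}\label{lem:geodesics}
Let $X$ be a wide limit. Then $X_0$ is connected, of dimension $d\in\{2,3\}$.
\begin{enumerate}
\item For each $x\in X_0$, almost every $y\in X_0$ is joined to $x$ by a unique minimizing geodesic of $X$. This geodesic lies in $X_0$, and $y$ is not conjugate to $x$ along it.
\item For $s\in S$ and small $r$, we have $\Vol_h(B_r(s)\cap X_0)\leqslant Cr^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a minimizing geodesic from $x$ to a point $s\in S$. If a minimizing geodesic from $x$ to $y$ passes through $s$, then $y$ lies on a minimizing extension of the fixed one. By (a), all these points $y$ lie on a single geodesic, which has measure zero since every component of $X_0$ has dimension at least $2$. By (d), the minimizing geodesics from $x$ to almost every $y$ therefore lie in $X_0$, and $X_0$ is connected. The geodesic is unique if $d(x,\cdot)$ is differentiable at $y$, and conjugate points have measure zero by Sard's theorem. This proves (1).

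By volume doubling, $B_{2r}(s)\setminus B_r(s)$ is covered by a bounded number of balls of radius $cr$ centered in $X_0$. On these balls, $h$ has sectional curvature at least $-Cr^{-2}$ by \eqref{eq:curvature} and O'Neill's formula. Each has volume at most $Cr^d$ by (d) and Bishop's inequality. Summing over dyadic annuli gives (2).
\end{proof}

\section{Bounding the volume of the collapsing orbits}\label{sec:density}

\begin{proposition}\label{prop:density}
On a wide limit $X$, the function $\rho$ is bounded near $S$.
\end{proposition}

\begin{proof}
Fix a smooth function $\varphi\geqslant0$ with compact support in $X_0$ and $\int\varphi\,d\mu=1$. Let $x\in X_0$ lie in a fixed small neighborhood of $S$, so that $r:=d(x,\cdot)$ satisfies $c\leqslant r\leqslant C$ on $\operatorname{supp}\varphi$. In this proof, constants depend on $X$ and $\varphi$ but not on $x$.

Let $y$ be as in Lemma \ref{lem:geodesics}(1), and let $\gamma\colon[0,r(y)]\to X_0$ be the geodesic from $x$ to $y$. Minimizing geodesics to nearby points are close to $\gamma$, so $r$ is smooth near $y$. Put $m:=d-1$, let $\theta(t)$ be the Jacobian determinant of $\exp_x$ at $t\gamma'(0)$, and define along $\gamma$
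$$P:=\frac mt+(\log\theta)'\qquad\text{and}\qquad H:=P+(\log\rho)'.$$
At $y$, these are $\Delta_hr$ and the weighted Laplacian $\rho^{-1}\operatorname{div}_h(\rho\nabla r)$. The Riccati inequality $P'\leqslant-P^2/m-\Ric_h(\gamma',\gamma')$ and the first part of \eqref{eq:reduced} give $H'\leqslant3-P^2/m$. Since $tP^2/m\geqslant2P-m/t$, we obtain
$$(tH)'\leqslant H-2P+\frac mt+3t=(\log\rho)'-(\log\theta)'+3t .$$
As $t\to0$, we have $tH\to m$ and $\theta\to1$. We integrate and use $-\log\theta\leqslant\theta^{-1}$ to get
\begin{equation}\label{eq:riccati}
 \log\rho(x)\leqslant\log\rho(y)+\frac1{\theta(y)}-r(y)H(y)+m+\frac32r(y)^2 .
\end{equation}

We now average \eqref{eq:riccati} in $y$ against $\varphi\,d\mu$. The initial vectors of the geodesics lie in a ball of bounded radius in $T_xX_0$, so the change of variables formula gives
\begin{equation}\label{eq:jacobian}
 \int\frac\varphi\theta\,d\mu\leqslant C\int_{\operatorname{supp}\varphi}\frac1\theta\dvol_h\leqslant C .
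\end{equation}
Near a point of $X_0\setminus\{x\}$, the function $r$ is the minimum of $r(z)+d(z,\cdot)$ over the points $z$ of a small sphere, so it is semiconcave. Its distributional weighted Laplacian is thus the sum of $H\mu$ and a nonpositive singular measure, and
\begin{equation}\label{eq:laplacian}
 -\int\varphi rH\,d\mu\leqslant\int\langle\nabla(\varphi r),\nabla r\rangle\,d\mu\leqslant C .
\end{equation}
The remaining terms of \eqref{eq:riccati} are bounded on $\operatorname{supp}\varphi$. Hence \eqref{eq:jacobian} and \eqref{eq:laplacian} give $\log\rho(x)\leqslant C$.
\end{proof}

The singular points are now removable for the second inequality of \eqref{eq:reduced}.

\begin{proposition}\label{prop:infinite}
Every wide limit satisfies $\mu(X)=+\infty$.
\end{proposition}

\begin{proof}
All integrals are over $X_0$ and with respect to $\mathrm{vol}_h$. Let $\eta\geqslant0$ be Lipschitz with compact support in $X\setminus S$. The function $\eta\min\{(\rho/\varepsilon-1)_+,1\}$ has compact support in the orbifold $\{\rho>0\}$. We multiply $\Delta_h\rho\geqslant3k\rho$ by it and integrate by parts. The term containing $|\nabla\rho|^2/\varepsilon$ has a favorable sign, so letting $\varepsilon\to0$ gives
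\begin{equation}\label{eq:weak}
 3k\int\eta\rho\leqslant-\int\langle\nabla\eta,\nabla\rho\rangle .
\end{equation}
For $\eta=\zeta^2\rho$, with $\zeta$ Lipschitz and compactly supported in $X\setminus S$, this implies
\begin{equation}\label{eq:caccioppoli}
 \int\zeta^2|\nabla\rho|^2\leqslant4\int\rho^2|\nabla\zeta|^2 .
\end{equation}

Fix $p\in X$ and $L$ so large that $N_2(S)\subset B_L(p)$. Mollifying $d(p,\cdot)$ in the local models gives a cutoff function $\psi$ equal to $1$ on $B_L(p)$ and to $0$ outside $B_{L+3}(p)$, whose Hessian in these models is bounded independently of $L$. Since $\Delta_h\psi$ is the horizontal trace of this Hessian, $|\Delta_h\psi|\leqslant C$.

By Lemma \ref{lem:geodesics}(2) and $d\geqslant2$, there are logarithmic cutoff functions $0\leqslant\zeta_i\leqslant1$ which vanish near $S$, tend to $1$ on $X\setminus S$, and satisfy $\int|\nabla\zeta_i|^2\to0$. Proposition \ref{prop:density} and \eqref{eq:caccioppoli} with $\zeta=\psi\zeta_i$ show that $\int\psi^2|\nabla\rho|^2<+\infty$. Consequently $\int\psi|\nabla\zeta_i||\nabla\rho|\to0$, and \eqref{eq:weak} with $\eta=\psi\zeta_i$ gives in the limit
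$$3k\,\mu(B_L(p))\leqslant-\int\langle\nabla\psi,\nabla\rho\rangle=\int\rho\,\Delta_h\psi\leqslant C\mu\bigl(X\setminus B_L(p)\bigr).$$
To justify the equality, replace $\rho$ by $(\rho-\varepsilon)_+$ and let $\varepsilon\to0$. If $\mu(X)$ were finite, the right-hand side would tend to $0$ as $L\to+\infty$, which is absurd.
\end{proof}

\section{Convexity of long necks}\label{sec:necks}

\begin{lemma}\label{lem:convex}
Let $X=\R$ be a limit with $S=\emptyset$, and let $t$ be its coordinate. Up to replacing $t$ by $-t$, the shape operator $A=\Hess t$ of the level sets of $t$ in the local models satisfies $A\geqslant\frac23$.
\end{lemma}

\begin{proof}
The algebra $\mathfrak n$ is abelian or Heisenberg, and acts locally simply transitively on the level sets $\Sigma$ of $t$. The Ricci curvature of $\Sigma$ therefore has eigenvalues $(-q,-q,q)$, where $q=q(t)\geqslant0$ vanishes in the abelian case. Put $H:=\operatorname{tr}A$, and let a prime denote the covariant derivative along a normal geodesic, continued from one local model to the next. The Riccati and Gauss equations give
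\begin{equation}\label{eq:ode}
 A'+HA=3+\Ric_\Sigma,\qquad H'=9-q-H^2\qquad\text{and}\qquad H^2-|A|^2=6-q .
\end{equation}
The curvature is bounded and the solution $A$ of the Riccati equation exists for all $t\in\R$, so $A$ is bounded. Hence $q$ is bounded by the last equation. Moreover $|H|\leqslant3$, since otherwise $H'\leqslant9-H^2$ would force $H$ to blow up in finite positive or negative time.

We claim that $q\leqslant1$. In the Heisenberg case, choose a basis $K_1$, $K_2$, $K_3=[K_1,K_2]$ of $\mathfrak n$. Then
$$q=\tfrac12e^{2w}\qquad\text{with}\qquad w:=\log\frac{|K_3|^2}{|K_1\wedge K_2\wedge K_3|}.$$
Put $e:=K_3/|K_3|$ and $a:=\langle Ae,e\rangle$. From $K_i'=AK_i$ we get $w'=2a-H$ and
$$a'=\langle A'e,e\rangle+2|Ae-ae|^2\geqslant3+q-Ha .$$
With the second equation of \eqref{eq:ode}, this gives
$$w''+Hw'\geqslant3(q-1).$$
The function $w$ is bounded above, so there is a sequence of times along which $w\to\sup w$, $w'\to0$ and $\limsup w''\leqslant0$. The claim follows.

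The last equation of \eqref{eq:ode} now gives $H^2\geqslant5$, and we choose the sign of $t$ so that $\sqrt5\leqslant H\leqslant3$. The first equation gives $A'+HA\geqslant2$. Since $A$ is bounded, we may integrate it from $-\infty$ in a parallel frame, and find
$$A(t)\geqslant2\int_{-\infty}^t\exp\Bigl(-\int_s^tH\Bigr)ds\geqslant\frac23 .\qedhere$$
\end{proof}

A \emph{tube} in $M_j$ is a region with a proper smooth function $\tau$ onto an interval such that $\frac12\leqslant|\nabla\tau|\leqslant2$ and $|\Hess\tau|\leqslant C$. We require its level sets, called \emph{slices}, to be closed connected infranilmanifolds whose shape operator in the direction of $\nabla\tau$ is at least $\frac12$. The flow of $-\nabla\tau/|\nabla\tau|^2$ contracts the induced metrics, so
\begin{equation}\label{eq:monotone}
 \text{the volume and the intrinsic diameter of the slices increase with }\tau .
\end{equation}
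We \emph{ascend} a tube when $\tau$ increases, and \emph{descend} it when $\tau$ decreases.

For $\delta>0$, we call $x\in M_j$ a \emph{neck point} if $d(x,S_j)>\delta^{-1}$ and $B_{1/\delta}(x)$ is $\delta$-close to $(-\delta^{-1},\delta^{-1})$ in the pointed Gromov-Hausdorff distance.

\begin{lemma}\label{lem:tubes}
There is $\delta\in(0,\frac1{100})$ such that the following holds for large $j$. Every neck point lies on a slice of a tube. This tube can be prolonged in either direction, by steps of length $1$ in $\tau$, for as long as its last slice contains a neck point.
\end{lemma}

\begin{proof}
Consider any neck points $x$ with $\delta\to0$ and $j\to+\infty$. The limit at $x$ is a line with $S=\emptyset$. Fukaya's fibration theorem, in the form of \cite[Theorem 2.6]{CFG92}, gives functions $\tau_x$ on $B_{20}(x)$ with bounded derivatives of all orders which converge to $t$. Their level sets over $[-10,10]$ are connected infranilmanifolds. The convergence is smooth in the local models, and we normalize $\tau_x$ by $\tau_x(x)=0$ and by the sign of Lemma \ref{lem:convex}.

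By contradiction, we deduce the following for any $\varepsilon>0$, if $\delta$ is small and $j$ is large. At every neck point $x$, we have $\bigl||\nabla\tau_x|-1\bigr|\leqslant\varepsilon$, and the level sets of $\tau_x$ have shape operator at least $\frac23-\varepsilon$. If $x'$ is a neck point with $\tau_x(x')=\pm1$, then $\tau_{x'}\pm1$ is $\varepsilon$-close to $\tau_x$ in $C^2(B_5(x))$.

To prolong the tube, we interpolate between $\tau_x$ and $\tau_{x'}\pm1$ with a cutoff function of $\tau_x$, between the slices through $x$ and $x'$. At most two functions are involved at any point, so the result is a tube if $\varepsilon$ is small.
\end{proof}

\section{Cutting along the necks}\label{sec:cut}

We fix $\delta$ as in Lemma \ref{lem:tubes}.

\begin{proposition}\label{prop:chain}
Along a subsequence, one of the following holds.
\begin{enumerate}
\item The manifolds $M_j$ converge to a compact narrow limit.
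\item Each $M_j$ is the union of a bounded number of regions converging to segments, and of a bounded number of tubes whose slices have diameters tending uniformly to $0$.
\end{enumerate}
In both cases, every limit of this subsequence is narrow.
\end{proposition}

\begin{proof}
The last assertion follows from (b). Write $S_j=\{s_j^1,\dots,s_j^n\}$ with $n$ fixed. We may assume that each $(M_j,s_j^i)$ converges to a limit $X^i$, and that the distances $d(s_j^i,s_j^{i'})$ converge in $[0,+\infty]$. A compact $X^i$ is narrow by Proposition \ref{prop:infinite}, and we are then in case (1). So we assume that no $X^i$ is compact.

Each narrow $X^i$ is a line or a half-line. Choose in it a segment containing the $2\delta^{-1}$-neighborhood of $S\cup\partial X^i$. We call the corresponding region of $M_j$, bounded by one or two slices, a \emph{core}. We use the same core for singular points at bounded distance from each other, so that distinct cores drift infinitely far apart. The boundary slices of the cores have intrinsic diameters tending to $0$. Each of them starts a tube which leaves the core and whose length tends to infinity.

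The complement of the cores has a bounded number of components. Let $W_j$ be one of them, with $W_j=M_j$ if there is no core. Along a subsequence, we are in one of two cases.

$\bullet$ \emph{Some tube descends from $\partial W_j$ into $W_j$.} We prolong it by Lemma \ref{lem:tubes} for as long as possible, and call the result $T_j$. By \eqref{eq:monotone}, its slices have diameters tending uniformly to $0$. The tube can return to its first slice only by crossing a core, and it stops before doing so, because no point within $\delta^{-1}$ of $S_j$ is a neck point. If the prolongation never stops, then $W_j\subset T_j$ by connectedness.

Otherwise, let $y_j$ be a point of the last slice. It is not a neck point, and the limit at $y_j$ is a line or a half-line by (b). If $d(y_j,S_j)$ is bounded, this limit is one of the narrow $X^i$. The last slice then lies inside the corresponding core, and again $W_j\subset T_j$. If $d(y_j,S_j)\to+\infty$, the limit cannot be a line, since $y_j$ would be a neck point. It is a half-line, and $W_j$ is covered by $T_j$ and a region converging to a segment. In all cases, $W_j$ has the form required in (2).

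$\bullet$ \emph{All tubes ascend from $\partial W_j$ into $W_j$.} We show that this case does not occur. The Bishop-Gromov inequality and the bounds on $\tau$ give $\Vol N_1(\partial W_j)\leqslant C\Vol\partial W_j$. The lengths of the ascending tubes tend to infinity, so \eqref{eq:monotone} implies
$$\Vol N_1(\partial W_j)=o(\Vol W_j).$$
Lemma \ref{lem:chopping} applied to $K=\overline{W_j}\setminus N_2(S_j\cap W_j)$ then gives
$$\Vol W_j\leqslant C\sum_{s\in S_j\cap W_j}\Vol B_2(s)+o(\Vol W_j).$$
Hence, along a subsequence, there is an index $i$ such that $s_j^i\in W_j$ and $\Vol W_j\leqslant C\Vol B_1(s_j^i)$. Since $s_j^i$ is in no core, $X^i$ is wide and the distance from $s_j^i$ to the cores tends to infinity. Every ball of fixed radius around $s_j^i$ is thus contained in $W_j$ for large $j$. It follows that $\mu(X^i)\leqslant C$, which contradicts Proposition \ref{prop:infinite}.
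\end{proof}

Assume now that $\diam M_j$ is bounded away from $0$. The \emph{special points} of a narrow limit $X$ are the points of $S\cup\partial X$. Away from them, the fibration theorem applies. By Proposition \ref{prop:chain}, $M_j$ is therefore a linear or cyclic chain made of a bounded number of pieces of two types:
\begin{itemize}
\item products of an infranil $3$-manifold with an interval;
\item compact connected regions $Q_j$ converging to a small closed ball $I$ around a special point $s$ of a limit $X$, with two boundary components if $s\notin\partial X$ and one if $s\in\partial X$.
\end{itemize}
We do not know the topology of $Q_j$, but it adds almost nothing to the fundamental group.

\begin{lemma}\label{lem:index}
Let $\Sigma_j$ be a component of $\partial Q_j$, and let $H_j\subset G_j$ be the images of $\pi_1(\Sigma_j)$ and $\pi_1(Q_j)$ in $\pi_1(M_j)$. For large $j$, we have $G_j=H_j$ if $s\notin\partial X$, and $[G_j:H_j]\leqslant2$ if $s\in\partial X$.
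\end{lemma}

\begin{proof}
Let $\hat M_j$ be the cover of $M_j$ with fundamental group $H_j$. It contains an isometric lift $\hat\Sigma_j$ of $\Sigma_j$. The adjacent component $\hat Q_j$ of the preimage of $Q_j$ has degree $n_j:=[G_j:H_j]$ over $Q_j$. We base $\hat M_j$ on $\hat\Sigma_j$ and normalize its volume by the same factor as that of $M_j$. A collar of $\Sigma_j$ of fixed width lifts isometrically, so a subsequence converges to some $(\hat X,\hat\mu)$. The covering maps converge to a submetry $\pi\colon\hat X\to X$, that is, a map sending each ball onto the ball of the same radius.

Let $J$ be the open interval of $X$ between $s$ and the limit of $\Sigma_j$, slightly extended past this limit. The product regions over compact subintervals of $J$ lift isometrically. Hence $\pi$ maps an open subset $\hat J\subset\hat X$ isometrically onto $J$, preserving the measure. By (b), $\hat X$ is one-dimensional. A submetry between such spaces is a local isometry, except that it may fold at an interior point of $\hat X$ lying over $\partial X$.

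Let $\hat s$ be the endpoint of $\hat J$ over $s$, and let $\hat I$ be the component of $\pi^{-1}(I)$ containing $\hat s$. It is at positive distance from the other components, so the connected sets $\hat Q_j$ converge to $\hat I$.

If $\pi$ does not fold at $\hat s$, then it maps $\hat I$ isometrically onto $I$. The preimage of $\Sigma_j$ in $\hat Q_j$ then lies in the lifted collar, so $n_j=1$. This is always the case if $s\notin\partial X$.

If $\pi$ folds at $\hat s$, then one sheet of the covering lies on the side of $\hat J$, and $n_j-1$ sheets lie on the other side. Since $\hat\mu$ is locally finite, we may assume that $n_j=n$ is constant. The density of $\hat\mu$ is then $\rho\circ\pi$ on one side of $\hat s$ and $(n-1)\rho\circ\pi$ on the other. It is continuous and positive at $\hat s$ by (b), so $n=2$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:collapse}]
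If the $M_j$ are oriented, apply Proposition \ref{prop:chain} to a subsequence converging to the given limit. Otherwise, pass to the orientation covers, which have twice the energy and twice the volume. The given limit is the quotient of a narrow limit by an isometric involution, so it is again in the list.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the theorem fails, there is a sequence satisfying \eqref{eq:sequence} such that no $\pi_1(M_j)$ is virtually polycyclic. This remains true for the orientation covers, so we assume that the $M_j$ are oriented. If $\diam M_j\to0$ along a subsequence, the generalized Margulis lemma \cite[Theorem 1]{KW11} shows that the finitely generated groups $\pi_1(M_j)$ are virtually nilpotent for large $j$, a contradiction.

Otherwise, $M_j$ is a chain as in Section \ref{sec:cut}. Let $H\subset\pi_1(M_j)$ be the image of the fundamental group of one cross section. It is a quotient of the fundamental group of an infranilmanifold, so it is finitely generated and virtually nilpotent. By Lemma \ref{lem:index}, this image does not change as the cross section moves through the pieces with two boundary components. We conclude by van Kampen's theorem.

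If the chain is cyclic, $\pi_1(M_j)$ is generated by $H$ and by a loop around the chain, which normalizes $H$. If the chain is linear, $\pi_1(M_j)$ is generated by $H$ and by the images of at most two terminal pieces, each of which contains $H$ with index at most $2$. In both cases $H$ is normal, and $\pi_1(M_j)/H$ is cyclic or generated by two involutions, hence virtually cyclic. So $\pi_1(M_j)$ is virtually polycyclic, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:moduli} and \ref{cor:finiteness}]
The theorems of Myers and Cheeger-Gromoll give $\lambda<0$. After scaling to $\Ric=-3g$, Theorem \ref{thm:main} and \eqref{eq:upper} give $v(\chi(M))\leqslant\Vol(M)\leqslant\frac{4\pi^2}3\chi(M)$. The Einstein constant at unit volume is $-3\sqrt{\Vol(M)}$, which proves Corollary \ref{cor:moduli}(1).

By \cite[Theorem 0.14]{CT06}, an upper bound on the energy and a lower bound on the total volume give a unit ball whose volume is bounded below. Taking its center as base point, Corollary \ref{cor:moduli}(2) follows from the orbifold compactness of noncollapsed Einstein $4$-manifolds with bounded energy \cite{BKN89,And92}.

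In Corollary \ref{cor:finiteness}, the rescaled metrics have bounded Ricci curvature, diameter and energy, and volume at least $v(N)$. By \cite{AC91}, only finitely many diffeomorphism types carry such metrics.
\end{proof}

\begin{thebibliography}{BKN89}

\bibitem[And92]{And92} M. T. Anderson, \emph{The $L^2$ structure of moduli spaces of Einstein metrics on $4$-manifolds}, Geom. Funct. Anal. 2 (1992).

\bibitem[And10]{And10} M. T. Anderson, \emph{A survey of Einstein metrics on $4$-manifolds}, Handbook of geometric analysis, No. 3, International Press, 2010.

\bibitem[AC91]{AC91} M. T. Anderson and J. Cheeger, \emph{Diffeomorphism finiteness for manifolds with Ricci curvature and $L^{n/2}$-norm of curvature bounded}, Geom. Funct. Anal. 1 (1991).

\bibitem[BKN89]{BKN89} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).

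\bibitem[CFG92]{CFG92} J. Cheeger, K. Fukaya and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992).

\bibitem[CG91]{CG91} J. Cheeger and M. Gromov, \emph{Chopping Riemannian manifolds}, Differential geometry, Pitman Monogr. Surveys Pure Appl. Math. 52, 1991.

\bibitem[CT06]{CT06} J. Cheeger and G. Tian, \emph{Curvature and injectivity radius estimates for Einstein $4$-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Den25]{Den25} Q. Deng, \emph{H\"older continuity of tangent cones in $\mathrm{RCD}(K,N)$ spaces and applications to nonbranching}, Geom. Topol. 29 (2025).

\bibitem[Fuk87]{Fuk87} K. Fukaya, \emph{Collapsing of Riemannian manifolds and eigenvalues of Laplace operator}, Invent. Math. 87 (1987).

\bibitem[Fuk88]{Fuk88} K. Fukaya, \emph{A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J. Differential Geom. 28 (1988).

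\bibitem[Gro82]{Gro82} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982).

\bibitem[KW11]{KW11} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem[KL16]{KL16} Y. Kitabeppu and S. Lakzian, \emph{Characterization of low dimensional $\mathrm{RCD}^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces 4 (2016).

\bibitem[LeB99]{LeB99} C. LeBrun, \emph{Kodaira dimension and the Yamabe problem}, Comm. Anal. Geom. 7 (1999).

\bibitem[LZ26]{LZ26} M. Li and R. Zhang, \emph{On the structure and asymptotic geometry of gravitational instantons, I}, arXiv:2612.10407.

\bibitem[Lot20]{Lot20} J. Lott, \emph{The collapsing geometry of almost Ricci-flat $4$-manifolds}, Comment. Math. Helv. 95 (2020); numbering as in arXiv:1708.06780.

\bibitem[NT18]{NT18} A. Naber and G. Tian, \emph{Geometric structures of collapsing Riemannian manifolds II}, J. Reine Angew. Math. 744 (2018).

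\bibitem[Ozu26]{Ozu26} T. Ozuch, \emph{Energy and topology of Ricci-flat $4$-manifolds}, arXiv:2611.33132.

\bibitem[PP03]{PP03} G. P. Paternain and J. Petean, \emph{Minimal entropy and collapsing with curvature bounded from below}, Invent. Math. 151 (2003).

\bibitem[Ron98]{Ron98} X. Rong, \emph{A Bochner theorem and applications}, Duke Math. J. 91 (1998).

\bibitem[SZ24]{SZ24} S. Sun and R. Zhang, \emph{Collapsing geometry of hyperk\"ahler $4$-manifolds and applications}, Acta Math. (2024); arXiv:2108.12991.

\end{thebibliography}

\end{document}
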